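\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{ex}[defin]{Example}
\newtheorem{remark}[defin]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathscr O}
\newcommand{\LL}{\mathscr L}
\newcommand{\RR}{\mathscr R}

\begin{document}

\title{The irregularity of smooth $n$-folds in $\PP^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Barth's Theorem a smooth complex $n$-fold in $\PP^N$ has irregularity $0$ when $N<2n$. We prove that for $N=2n$ the irregularity is unbounded, in every dimension and in every characteristic: given $n\ge 2$ and a hyperelliptic curve of genus $g$, there is a smooth $n$-fold in $\PP^{2n}$ of irregularity $g$ fibred over that curve. In positive characteristic the Frobenius morphism allows many more base curves, and every smooth plane curve is dominated by a smooth surface in $\PP^4$.
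\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Let $X\subset\PP^N_k$ be a smooth connected variety of dimension $n\ge 2$ over an algebraically closed field $k$, and let $q(X)=h^1(\OO_X)$ be its irregularity. The question considered here is how far a small codimension restricts $q(X)$. Over the complex numbers the basic result is the following:

\begin{thm}[Barth, \cite{Barth}] \label{T:Barth}
If $k=\mathbb C$, the restriction $H^i(\PP^N,\mathbb C)\to H^i(X,\mathbb C)$ is an isomorphism for $i\le 2n-N$. In particular, $q(X)=0$ if $N<2n$.
\end{thm}

Every smooth projective $n$-fold embeds in $\PP^{2n+1}$, so the remaining case is $N=2n$. Here irregular varieties exist, but few have been found. In every dimension there are the elliptic scrolls of degree $2n+1$. In $\PP^4$ there are also abelian and bielliptic surfaces (\cite{HM}, \cite{ADHPR}), the elliptic conic bundles of \cite{ADS} and the elliptic surfaces of \cite{AR}. Ciliberto and Hulek found a threefold in $\PP^6$ with $q=2$ (\cite{CH1}), and proved that their abelian scrolls cannot give $q\ge 3$ in any $\PP^{2n}$ (\cite{CH2}). For surfaces in $\PP^4$ it has been conjectured that $q\le 2$ (see \cite{NR1}, \cite{NR2}). We know of no published example with $q\ge 3$ for any $n\ge2$.

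Our main result is that every positive value of the irregularity occurs, in every dimension:

\begin{thm} \label{T:1}
Let $k$ have any characteristic and let $n\ge 2$. Let $C$ be a smooth projective curve of genus $g\ge 1$ with a morphism of degree $2$ to $\PP^1$. Then there exist a smooth connected $n$-fold $X\subset\PP^{2n}$ and a surjective morphism $\pi\colon X\to C$ such that:
\begin{enumerate}
\item $q(X)=g$, and $h^t(\OO_X)=0$ for $1<t<n$;
\item every fibre of $\pi$ is a complete intersection in $\PP^{2n}$ of type
\[(1,g,g^2,\dots,g^{n-1},(g+1)g^{n-1});\]
\item $\deg X=2(g+1)\,g^{n(n-1)/2}\,(1+g+\dots+g^{n-1})$;
\item $\omega_X$ is ample if $g\ge 2$.
\end{enumerate}
\end{thm}

For surfaces in positive characteristic the base need not be hyperelliptic:

\begin{thm} \label{T:2}
Let $k$ have characteristic $p>0$ and let $e=p^r$, with $r\ge 1$. Let $C\subset\PP(1,1,e)$ be a smooth curve of equation
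\begin{equation} \label{E:F}
\mu^j+a_1\mu^{j-1}+\dots+a_j=0,
\end{equation}
where $a_i\in k[u_0,u_1]$ is a form of degree $ie$. Suppose that $j\le e$, or that $j=e+1$ and $a_1=0$. Then there is a smooth connected surface $X\subset\PP^4$ of degree $je^2(e-1)$, fibred over $C$, with $q(X)=g(C)=(j-1)(je-2)/2$.

In particular, every smooth plane curve over $k$ is the image of a morphism from a smooth surface in $\PP^4$.
\end{thm}

Throughout, curves are projective and connected. A line bundle on $C$, or a section of it, keeps its name when pulled back to a scheme over $C$. In both theorems $\pi$ is surjective and $h^1(\OO_X)=g(C)$. So $q(X)$ is also the dimension of the Albanese variety of $X$, even in positive characteristic.

Here is an outline of the proof. We look first for a cone in $\Af^{2n+1}$ that is homogeneous for suitable unequal weights, is smooth away from the origin, and maps onto $C$ there. Let $u$ be the pencil of degree $2$ on $C$. The equations $u\wedge y_1=\dots=u\wedge y_n=0$ define a vector bundle in $C\times\Af^{2n}$, which maps two to one onto the cone over the Segre variety $\PP^1\times\PP^{n-1}$. In Section 3 we perturb these equations one after the other, so that on the locus $y_1=\dots=y_{i-1}=0$, $y_i\ne0$ the determinant $y_i\wedge y_{i+1}$ separates the two sheets. For $i=n$ one further coordinate does the same job, and Theorem \ref{T:emb} gives an embedding. In Section 4 we pull this cone back to $\PP^{2n}$ by general forms whose degrees are the weights.

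The obstructions to the perturbations lie in the groups $H^1$ of certain line bundles on $C$. For a hyperelliptic curve these groups vanish for degree reasons. Remark \ref{R:obs} shows that the obstructions do not vanish in general. In Theorem \ref{T:2} they are removed by raising the equation $u\wedge y_2=\psi$ to the power $p^r$.

The use of a punctured affine space with unequal weights goes back to Horrocks' constructions of vector bundles (\cite{Hor}). Pulling back along a finite endomorphism of projective space is the usual way of multiplying the known examples (\cite{ADHPR}). Our starting point was Bonacini's paper \cite{Bon}, where Frobenius twists of the incidence equation and a Frobenius pull-back give the sharp form of Laudal's Lemma in characteristic $p$. The closest earlier example is the conic bundle of Abo, Decker and Sasakura, which is the case $n=2$, $g=1$ of Theorem \ref{T:1}. All our varieties are fibred over a curve, and we do not settle whether $q$ is bounded for varieties without irrational pencils.

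\section{Curves in a weighted plane}

For two pairs $v=(v_0,v_1)$ and $v'=(v'_0,v'_1)$ we write $v\wedge v'=v_0v'_1-v_1v'_0$.

Let $C$ be a smooth curve and let $\LL$ be a line bundle of degree $j>0$ on $C$. Let $u=(u_0,u_1)$ be a pair of sections of $\LL$ without common zeros, and put $U_l=\{u_l\neq 0\}$ for $l=0,1$. The variety
\[L=\{(c,v)\in C\times\Af^2\mid u(c)\wedge v=0\}\]
is the total space of $\LL^{-1}$. On it $v=\lambda u$, where $\lambda$ is the tautological section of $\LL^{-1}$. We denote by $L^\circ$ the complement of the zero section. If $\mu\in H^0(\LL^e)$, then $\mu\lambda^e$ is a regular function on $L$.

\begin{defin} \label{D:model}
Let $e\ge 2$ and $\mu\in H^0(\LL^e)$. We call $(\LL,u,\mu)$ a \emph{plane model of weight $e$} of $C$ if the morphism
\[\varphi=(v,\mu\lambda^e)\colon L^\circ\longrightarrow(\Af^2\setminus\{0\})\times\Af^1\]
is a closed immersion.
\end{defin}

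A smooth curve in $\PP(1,1,e)$ with an equation of the form \eqref{E:F} has such a model, with $\LL=\OO_C(1)$ of degree $j$. Indeed, $u\ne0$ on its punctured affine cone, and this punctured cone is $L^\circ$.

\begin{lemma} \label{L:hyp}
Suppose that $C$ has genus $g\ge1$ and that $\deg\LL=2$. Then:
\begin{enumerate}
\item $H^1(\LL^m)=0$ for every $m\ge g$;
\item there is a section $\mu$ such that $(\LL,u,\mu)$ is a plane model of weight $e=g+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement holds because $2m>2g-2$.

The bundle $\LL^e$ has degree $2g+2$, so it is very ample and has $g+3$ independent sections. The monomials of degree $e$ in $u_0,u_1$ give $g+2$ of them. Choose $\mu$ completing them to a basis. By very ampleness the coordinate ring of $U_0$ is generated by $u_1/u_0$ and $\mu/u_0^e$. The open set $\{v_0\ne0\}$ of $L^\circ$ is $U_0\times\Gm$, so its coordinate ring is generated by $v_0^{\pm1}$, $v_1/v_0$ and $\mu\lambda^e/v_0^e$. Thus $\varphi$ is a closed immersion over $\{v_0\neq0\}$. The same argument works over $\{v_1\ne0\}$.
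\end{proof}

\section{Towers over a curve}

Fix a plane model $(\LL,u,\mu)$ of weight $e$ of $C$ and put $w=e-1\ge1$. We use pairs of coordinates $y_i=(y_{i0},y_{i1})$, for $i\ge1$, and give both entries of $y_i$ the weight $w^{i-1}$.

We are going to build closed subschemes $T_i\subset C\times\Af^{2i}$ which are homogeneous for these weights. The direct image of $\OO_{T_i}$ on $C$ is then a graded algebra $\RR_i=\bigoplus_{\delta\ge0}\RR_{i,\delta}$. A section of $\LL^\varepsilon$ on $T_i$ \emph{has degree $\delta$} if it belongs to $H^0(C,\RR_{i,\delta}\otimes\LL^\varepsilon)$.

Start with $T_0=C$ and $\psi_0=0$. Given $T_{i-1}$ and a section $\psi_{i-1}$ of $\LL$ on $T_{i-1}$ of degree $w^{i-1}$, define:
\begin{equation} \label{E:T}
T_i=\{u\wedge y_i=\psi_{i-1}\}\subset T_{i-1}\times\Af^2.
\end{equation}
A section of positive degree vanishes where all the coordinates do. So $T_i$ contains the zero section $C\times\{0\}$, and the closed subscheme
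\[L_i=\{y_1=\dots=y_{i-1}=0\}\subset T_i\]
is defined in $C\times\Af^2$ by $u\wedge y_i=0$. In other words $L_i$ is a copy of $L$, on which $y_i=\lambda u$.

\begin{defin} \label{D:tower}
A \emph{tower of height $n$} consists of $T_1,\dots,T_n$ and $\psi_1,\dots,\psi_{n-1}$ as above, together with a regular function $\theta$ on $T_n$ of degree $ew^{n-1}$, such that:
\begin{equation} \label{E:lead}
\psi_i|_{L_i}=\mu\lambda^{w}\quad(1\le i\le n-1),\qquad \theta|_{L_n}=\mu\lambda^{e}.
\end{equation}
\end{defin}

To produce towers we need to know the sheaves $\RR_{i,\delta}$.

\begin{lemma} \label{L:filt}
Let $i\ge1$ and let $T_1,\dots,T_i$ be defined by \eqref{E:T}.
\begin{enumerate}
\item Over $U_0$ and over $U_1$ the morphism $T_i\to C$ is a trivial bundle with fibre $\Af^i$. In particular $T_i$ is smooth of dimension $i+1$.
\item $\RR_{i,\delta}$ has a finite filtration whose quotients are bundles $\LL^s$ with $s\ge\delta/w^{i-1}$.
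\item For $m\ge0$, restriction to $L_i$ gives an exact sequence
\[0\to\mathscr K\to\RR_{i,mw^{i-1}}\to\LL^m\to0,\]
where $\mathscr K$ has a finite filtration whose quotients are bundles $\LL^s$ with $s\ge m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $U_0$ equation \eqref{E:T} can be solved for $y_{i1}$, and over $U_1$ for $y_{i0}$. So over $U_l$ the section $\tau_l=y_{il}/u_l$ of $\LL^{-1}$ is a coordinate on the fibres of $T_i\to T_{i-1}$. This gives (1) by induction. Over $U_0\cap U_1$ we have:
\begin{equation} \label{E:glue}
\tau_1-\tau_0=\frac{\psi_{i-1}}{u_0u_1}.
\end{equation}
The right hand side comes from $T_{i-1}$, so the filtration of $\RR_i$ by the degree in $\tau_l$ is defined on all of $C$. On $\RR_{i,\delta}$ its quotients are:
\begin{equation} \label{E:quot}
\RR_{i-1,\delta-aw^{i-1}}\otimes\LL^a,\qquad 0\le a\le\delta/w^{i-1}.
\end{equation}
Put $\delta'=\delta-aw^{i-1}$. The sheaf $\RR_{i-1,\delta'}$ is filtered by bundles $\LL^{s'}$ with $s'\ge\delta'/w^{i-1}$. For $i=1$ this holds because $\RR_{0,\delta'}=0$ unless $\delta'=0$. For $i>1$ it follows by induction from (2), since $w\ge1$. Hence each sheaf \eqref{E:quot} is filtered by bundles $\LL^s$ with $s=s'+a\ge\delta/w^{i-1}$, which proves (2).

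Now let $\delta=mw^{i-1}$. A local section of $\RR_{i,\delta}$ is a polynomial of degree at most $m$ in $\tau_l$. The coefficient of $\tau_l^m$ is a local section of $\LL^m$. The other coefficients have positive degree in $y_1,\dots,y_{i-1}$, so they vanish on $L_i$. Moreover $\tau_l|_{L_i}=\lambda$. Thus restriction to $L_i$ is the projection onto the quotient \eqref{E:quot} with $a=m$, and $\mathscr K$ is filtered by the quotients with $a<m$. This proves (3).
\end{proof}

\begin{prop} \label{P:hyp}
The plane model of Lemma \ref{L:hyp} has towers of every height.
\end{prop}
\begin{proof}
Here $w=g$. Let $m\ge g$ and $\varepsilon\ge0$, and let $\mathscr K$ be as in Lemma \ref{L:filt}. By Lemma \ref{L:hyp} we have $H^1(\mathscr K\otimes\LL^\varepsilon)=0$. So for every $\nu\in H^0(\LL^{m+\varepsilon})$ the section $\nu\lambda^m$ extends from $L_i$ to a section of $\LL^\varepsilon$ on $T_i$ of degree $mw^{i-1}$.

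Once $T_i$ is constructed, take $\nu=\mu$, $m=w$ and $\varepsilon=1$. This gives $\psi_i$, of degree $w^i$, and hence $T_{i+1}$. On $T_n$ take $\nu=\mu$, $m=e$ and $\varepsilon=0$ to get $\theta$.
\end{proof}

\begin{prop} \label{P:frob}
Under the hypotheses of Theorem \ref{T:2}, the curve $C$ has a tower of height $2$.
\end{prop}
\begin{proof}
We have $T_1=L$. Call $\lambda_1$ its tautological section and put $\psi_1=\mu\lambda_1^{w}$. This defines $T_2$, and only $\theta$ remains to be found.

By the assumptions on $j$, equation \eqref{E:F} allows us to write $\mu^{e+1}=\sum_{i=0}^{e-1}b_i\mu^i$ on $C$, where $b_i$ is a form in $u_0,u_1$ of degree $e(e+1-i)\ge 2e$. Every such form lies in the ideal $(u_0^e,u_1^e)$. So:
\[\mu^{e+1}=u_0^ef_1-u_1^ef_0\]
for some $f_0,f_1\in H^0(\LL^{e^2})$. Since $e$ is a power of $p$, from \eqref{E:glue} we get:
\[\mu\tau_1^e-\mu\tau_0^e=\frac{\mu^{e+1}\lambda_1^{ew}}{u_0^eu_1^e}
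=\Big(\frac{f_1}{u_1^e}-\frac{f_0}{u_0^e}\Big)\lambda_1^{ew}.\]
Therefore the two functions $\mu\tau_l^e-f_l\lambda_1^{ew}/u_l^e$, defined over $U_l$, glue to a function $\theta$ of degree $ew$ on $T_2$. On $L_2$ we have $\lambda_1=0$ and $\tau_l=\lambda$, so that $\theta|_{L_2}=\mu\lambda^e$.
\end{proof}

\begin{remark} \label{R:obs}
Let $C$ be given by \eqref{E:F}, in any characteristic. By \eqref{E:glue}, the first obstruction to extending $\mu\lambda^e$ from $L_2$ to $T_2$ is the \v Cech class of $e\mu^2/(u_0u_1)$ in
\[H^1(\LL^{2e-2})=\bigoplus_{i=0}^{j-1}\mu^i\,H^1(\OO_{\PP^1}(2e-2-ie)).\]
This class is nonzero when $j\ge3$ and $e\ne0$ in $k$. So for $j\ge3$ Proposition \ref{P:frob} has no analogue in characteristic $0$.
\end{remark}

The purpose of conditions \eqref{E:lead} is the following result. We denote by $T_n^\circ$ the complement of the zero section in $T_n$.

\begin{thm} \label{T:emb}
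For every tower of height $n$ the morphism
\[\iota=(y_1,\dots,y_n,\theta)\colon T_n\longrightarrow\Af^{2n+1}\]
satisfies $\iota^{-1}(\Af^{2n+1}\setminus\{0\})=T_n^\circ$, and it restricts to a closed immersion of $T_n^\circ$ in $\Af^{2n+1}\setminus\{0\}$.
\end{thm}
\begin{proof}
The first statement holds because $\theta$ vanishes on the zero section. Since $T_n$ is closed in $C\times\Af^{2n}$, it is proper over $\Af^{2n}$, and so $\iota$ is proper. It is therefore enough to show that the scheme-theoretic fibre $\Sigma$ of $\iota$ over a closed point $(z_1,\dots,z_n,\zeta)\neq0$ is empty or a reduced point. Indeed, $\iota$ is then finite over $\Af^{2n+1}\setminus\{0\}$, and a closed immersion there by Nakayama's Lemma.

Suppose that $\Sigma$ is not empty. Then the pairs $z_i$ are not all zero. Let $i$ be the least index with $z_i\ne0$. The scheme $\Sigma$ is closed in $C\times\{(z_1,\dots,z_n)\}$, so the projection $T_n\to T_i$ embeds it in $T_i$. By the choice of $i$ it becomes a subscheme of $L_i$, on which
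\[\lambda u=z_i\ne0.\]
If $i<n$, then by \eqref{E:T} and \eqref{E:lead} the following equalities of functions hold on $\Sigma$:
\[\mu\lambda^e=\lambda\psi_i=\lambda\,(u\wedge y_{i+1})=z_i\wedge z_{i+1}.\]
If $i=n$, then $\mu\lambda^e=\theta=\zeta$ on $\Sigma$. In both cases $\Sigma$ is a subscheme of a single fibre of $\varphi=(\lambda u,\mu\lambda^e)$. By Definition \ref{D:model} that fibre is a reduced point.
\end{proof}

\section{Proof of the main theorem}

Theorems \ref{T:1} and \ref{T:2} will both follow from the next statement.

\begin{thm} \label{T:gen}
Let $(\LL,u,\mu)$ be a plane model of weight $e=w+1$ of $C$, with $\deg\LL=j$, which has a tower of height $n\ge2$. Put $\sigma=1+w+\dots+w^{n-1}$. Then there exist a smooth connected $n$-fold $X\subset\PP^{2n}$ and a surjective morphism $\pi\colon X\to C$ such that:
\begin{enumerate}
\item $H^t(\OO_X)\cong H^t(\OO_C)$ for $t<n$;
\item the fibres of $\pi$ are complete intersections of type $(1,w,\dots,w^{n-1},ew^{n-1})$;
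\item $\deg X=je\sigma w^{n(n-1)/2}$;
\item $\omega_X\cong\pi^{\star}(\omega_C\otimes\LL^n)\otimes\OO_X(\sigma+ew^{n-1}-2n-1)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $W=\iota(T_n^\circ)$. By Lemma \ref{L:filt} and Theorem \ref{T:emb} this is a smooth closed subvariety of codimension $n$ in $\Af^{2n+1}\setminus\{0\}$. It is stable under the action of $\Gm$ with weights
\[1,\,1,\,w,\,w,\,\dots,\,w^{n-1},\,w^{n-1},\,ew^{n-1}.\]
Let $V$ be the vector space of all $\Phi=(Y_1,\dots,Y_n,\Theta)$, where $Y_i$ is a pair of forms of degree $w^{i-1}$ in $x_0,\dots,x_{2n}$ and $\Theta$ is a form of degree $ew^{n-1}$. The argument has four steps.

\begin{step}
For general $\Phi\in V$ the entries of $\Phi$ have no common zero in $\PP^{2n}$, and the subscheme $X=\{x\in\PP^{2n}\mid\Phi(x)\in W\}$ is smooth of dimension $n$ at each of its points.
\end{step}
\begin{proof}[Proof of Step 1]
Consider a standard chart $\Af^{2n}=\{x_l=1\}$ of $\PP^{2n}$, on which $\Phi$ is a morphism to $\Af^{2n+1}$. Fix a point $x$ of the chart. All the degrees are positive, so the linear map
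\[V\to\Af^{2n+1}\times\operatorname{Hom}(k^{2n},k^{2n+1}),\qquad \Phi\mapsto(\Phi(x),d_x\Phi)\]
is surjective, in any characteristic.

The condition $\Phi(x)=0$ has codimension $2n+1$ in $V$. The condition $\Phi(x)\in W$ has codimension $n$. Given the value $\Phi(x)\in W$, the map induced by $d_x\Phi$ from $k^{2n}$ to the $n$-dimensional normal space of $W$ fails to be surjective in codimension $n+1$. So the set of those $\Phi$ that vanish at $x$, or meet $W$ non-transversally at $x$, has codimension $2n+1$.

Since $x$ moves in dimension $2n$, a general $\Phi$ avoids $0$ and is transversal to $W$ on every chart. The smooth schemes $\Phi^{-1}(W)$ agree on the overlaps of the charts, because $W$ is stable under $\Gm$.
\end{proof}

Fix such a $\Phi$. Put $Z_0=C\times\PP^{2n}$ and $\OO(a,b)=\LL^a\boxtimes\OO_{\PP^{2n}}(b)$.

\begin{step}
There is a chain $Z_0\supset Z_1\supset\dots\supset Z_{n+1}$ in which $Z_i$ is an effective Cartier divisor in $Z_{i-1}$. Its class is $\OO(1,w^{i-1})$ for $i\le n$ and $\OO(0,ew^{n-1})$ for $i=n+1$. The projection to $\PP^{2n}$ identifies $Z_{n+1}$ with $X$, and the projection $\pi\colon X\to C$ is surjective and satisfies (2).
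\end{step}
\begin{proof}[Proof of Step 2]
For $1\le i\le n$ let $Z_i$ be the subscheme of the points $(c,x)$ such that $(c,Y_1(x),\dots,Y_i(x))\in T_i$. It is well defined because $T_i$ is homogeneous. By \eqref{E:T} it is the zero scheme in $Z_{i-1}$ of
\[u\wedge Y_i-\psi_{i-1}(Y_1,\dots,Y_{i-1})\in H^0\big(\OO_{Z_{i-1}}(1,w^{i-1})\big).\]
Let $Z_{n+1}$ be the zero scheme in $Z_n$ of
\[\Theta-\theta(Y_1,\dots,Y_n)\in H^0\big(\OO_{Z_n}(0,ew^{n-1})\big).\]
Over each chart, the projection $Z_{n+1}\to\PP^{2n}$ is the base change of $\iota$ by $\Phi$. As $\Phi$ avoids $0$, Theorem \ref{T:emb} shows that it is an isomorphism onto $X$.

Over the affine open sets $U_0$ and $U_1$, the sections $\psi_i$ and $\theta$ are restrictions of homogeneous polynomials in the coordinates $y$. So $Z_i$ is locally defined in $Z_0$ by $i$ equations. Moreover the fibre of $Z_{n+1}$ over a point $c\in C$ is defined in $\PP^{2n}$ by $n+1$ forms of degrees $1,w,\dots,w^{n-1},ew^{n-1}$, and the first $i$ of them define the fibre of $Z_i$.

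The morphism $\Phi\colon\Af^{2n+1}\to\Af^{2n+1}$ is finite, because its entries are forms with no nontrivial common zero. It maps the affine cone over the fibre of $Z_{n+1}$ into the image under $\iota$ of the fibre of $T_n$, which has dimension $n$. So the fibre of $Z_{n+1}$ has dimension at most $n-1$, and the $n+1$ forms are a regular sequence. This proves (2) and the surjectivity of $\pi$.

It also follows that $\dim Z_i\le 2n+1-i$. Since $Z_0$ is smooth, the local equations of $Z_i$ are a regular sequence, and so $Z_i$ is an effective Cartier divisor in $Z_{i-1}$.
\end{proof}

\begin{step}
$H^t(\OO_X)\cong H^t(\OO_C)$ for $t<n$. In particular $X$ is connected.
\end{step}
\begin{proof}[Proof of Step 3]
Let $a\ge0$ and $b\ge1$. By the K\"unneth formula $H^t(\OO_{Z_0}(-a,-b))=0$ for $t<2n$, and also for $t=2n$ if $a\ge1$. For $1\le i\le n$ we have the exact sequence:
\[0\to\OO_{Z_{i-1}}(-a-1,-b-w^{i-1})\to\OO_{Z_{i-1}}(-a,-b)\to\OO_{Z_i}(-a,-b)\to0.\]
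By induction on $i$ it gives:
\[H^t(\OO_{Z_i}(-a,-b))=0\quad\text{for } t<2n+1-i,\ \ 1\le i\le n.\]
Hence, for $1\le i\le n+1$, the ideal sheaf of $Z_i$ in $Z_{i-1}$ has no cohomology in degrees less than $2n+2-i$. So $H^t(\OO_{Z_{i-1}})\to H^t(\OO_{Z_i})$ is bijective for $t<2n+1-i$. For $t<n$ all these maps are bijective, and $H^t(\OO_{Z_0})=H^t(\OO_C)$.
\end{proof}

\begin{step}
Formulas (3) and (4) hold.
\end{step}
\begin{proof}[Proof of Step 4]
Let $\ell$ and $h$ be the classes of $\OO(1,0)$ and $\OO(0,1)$. Then $\ell^2=0$, $h^{2n+1}=0$ and $\ell h^{2n}=j$. By Step 2:
\[\deg X=ew^{n-1}h^{n+1}\prod_{i=1}^n(\ell+w^{i-1}h)=je\,w^{n(n-1)/2}\sum_{i=1}^nw^{n-i}.\]
Formula (4) follows from $\omega_{Z_0}=\omega_C\boxtimes\OO_{\PP^{2n}}(-2n-1)$ by applying adjunction along the chain.
\end{proof}

The four steps together prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
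Let $\LL$ and $u$ be given by the morphism $C\to\PP^1$. By Lemma \ref{L:hyp} and Proposition \ref{P:hyp} we can apply Theorem \ref{T:gen} with $j=2$, $w=g$ and $e=g+1$. This gives the first three statements.

If $g\ge2$, then $\sigma+ew^{n-1}\ge 2^n-1+3\cdot2^{n-1}>2n+1$. So $\omega_X$ is the product of a nef line bundle and an ample one, and it is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
By Proposition \ref{P:frob} we can apply Theorem \ref{T:gen} with $n=2$. The genus of $C$ is computed from $\omega_C=\OO_C(je-e-2)$.

Let now $C_0\subset\PP^2$ be a smooth curve of degree $j$ and equation $F_0=0$. Choose coordinates so that $(0:0:1)$ is not on $C_0$ and does not lie on every tangent line of $C_0$. Then we may take $F_0$ monic in the last variable, and the projection $C_0\to\PP^1$ from this point is separable.

Choose $e=p^r\ge j$, with $r\ge1$. Let $(G_0:G_1)\colon\PP^1\to\PP^1$ be a separable morphism of degree $e$ whose branch locus is disjoint from that of the projection. For example, take $z\mapsto z^e+z$ followed by a general automorphism. The curve
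\[C=\{F_0(G_0(u),G_1(u),\mu)=0\}\subset\PP(1,1,e)\]
is the fibre product of the two morphisms. It is smooth, because over each point of $\PP^1$ one of them is \'etale, and it is connected, because it is an ample divisor. So the first part of the theorem applies to $C$, and $C$ maps onto $C_0$.
\end{proof}

\section{Examples}

We end with some small cases of the two theorems, and with a description of the first floors of the tower that does not use cohomology.

\begin{ex}
Take $n=3$ and $g=3$. The weights are $(1,1,3,3,9,9,36)$. We obtain a smooth threefold in $\PP^6$ of degree $2808$ and irregularity $3$, with ample canonical bundle. It is fibred in complete intersection surfaces of type $(1,3,9,36)$.

For $g=1$ and any $n$ we obtain a quadric fibration of degree $4n$ in $\PP^{2n}$ over an elliptic curve. For $n=2$ this is an elliptic conic bundle of degree $8$, as in \cite{ADS}.
\end{ex}

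\begin{ex}
Suppose that $\operatorname{char}k\ne2$, and let $C$ be the curve $\mu^2=f(u_0,u_1)$, where $f$ is a form of degree $2e$ with distinct roots. Write $Y=y_1$, $B=y_2$ and $m=Y\wedge B$. On $T_2$ we have $Y=\lambda_1u$ and $m=\mu\lambda_1^e$, so that $m^2=f(Y)$.

Every monomial of degree $3e-1$ in $Y$ is divisible by $Y_0^e$ or by $Y_1^e$. So we can write:
\[f(Y)\sum_{i=0}^{e-1}(Y_0B_1)^i(Y_1B_0)^{e-1-i}=Y_0^eP_1-Y_1^eP_0,\]
where $P_0$ and $P_1$ have degree $2e-1$ in $Y$ and degree $e-1$ in $B$. On $T_2$ the left hand side equals $m(Y_0^eB_1^e-Y_1^eB_0^e)$. Therefore:
\[\theta=\frac{mB_0^e-P_0}{Y_0^e}=\frac{mB_1^e-P_1}{Y_1^e}\]
is a well defined rational function. Over $U_l$ it equals $(\mu B_l^e-\lambda_1^{e-1}P_l(u,B))/u_l^e$. So it is regular on $T_2$, and it restricts to $\mu\lambda^e$ on $L_2$.

Thus for $n=2$ the closure of $W$ is obtained from the hypersurface $(Y\wedge B)^2=f(Y)$ of $\Af^4$ by adjoining the single function $\theta$. This function separates the two sheets of the hypersurface along the plane $Y=0$.
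\end{ex}

\begin{ex}
Let $\operatorname{char}k=2$. In Theorem \ref{T:2} take $e=2$, $j=3$ and the curve $\mu^3=f(u_0,u_1)$, where $f$ is a sextic with distinct roots. This curve is smooth of genus $4$. The weights are $(1,1,1,1,2)$, and the fibres of $\pi$ have type $(1,1,2)$. So $\PP^4$ contains a smooth conic bundle of degree $12$ and irregularity $4$.

Over $\mathbb C$ a smooth conic bundle in $\PP^4$ is either rational, or elliptic of degree $8$ (\cite{ES}, \cite{BR}; see \cite[Theorem 0.2]{ADS}). That classification therefore fails in characteristic $2$.
\end{ex}

\end{document}
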